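\documentclass[11pt, a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{defn}[thm]{Definition}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{rem}[thm]{Remark}
\newtheorem*{thmn}{Theorem}
\newtheorem*{Defn}{Definition}

\def\Q{\mathbb{Q}}
\def\Z{\mathbb{Z}}
\def\C{\mathbb{C}}
\def\A{\mathbb{A}}
\def\T{\mathbb{T}}
\def\K{\mathbb{K}}
\def\til{\widetilde}
\def\cA{\mathcal{A}}
\def\cC{\mathcal{C}}
\def\cE{\mathcal{E}}
\def\cH{\mathcal{H}}
\def\cO{\mathcal{O}}
\def\cX{\mathcal{X}}
\def\fg{\mathfrak{g}}
\def\fm{\mathfrak{m}}
\def\fn{\mathfrak{n}}
\def\fp{\mathfrak{p}}
\def\fq{\mathfrak{q}}
\def\fz{\mathfrak{z}}
\def\GL{\operatorname{GL}}
\def\SL{\operatorname{SL}}
\def\PGL{\operatorname{PGL}}
\def\Hom{\operatorname{Hom}}
\def\Ext{\operatorname{Ext}}
\def\Tor{\operatorname{Tor}}
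\def\Frob{\operatorname{Frob}}
\def\Fil{\operatorname{Fil}}
\def\gr{\operatorname{gr}}
\def\tr{\operatorname{tr}}
\def\ad{\operatorname{ad}}

\title{A $p$-adic Labesse--Langlands Multiplicity Formula}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove a multiplicity formula for the completed cohomology of definite special unitary groups of any rank, at unobstructed points with irreducible Galois representation. Every part of a global $p$-adic $L$-packet occurs, with an explicit multiplicity.
\end{abstract}
\maketitle

\section{Introduction}
This article gives a $p$-adic counterpart of the multiplicity formula of Labesse and Langlands \cite{LL}. Ludwig \cite{Lud1} showed that a non-automorphic member of an $L$-packet for an inner form of $\SL_2$ can give rise to a $p$-adic eigenform, and noted that no notion of a global $p$-adic $L$-packet was available to account for this. We define such packets for definite special unitary groups and compute their contribution to completed cohomology. There is no condition on slopes, and the Hecke eigenvalues need not be classical. In the classical theory a packet is divided into parts indexed by the characters of a finite group, and only the part with trivial character is automorphic. We find that $p$-adically this part occurs exactly once, and that all the other parts occur as well, in general many times.

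The setting is as follows. Let $F$ be a totally real field of degree $d$, let $E/F$ be a CM extension, and let $V$ be a totally definite Hermitian space of dimension $n\geq 2$. Put $\til G=\mathrm{U}(V)$ and $G=\mathrm{SU}(V)$. For $n=2$ the groups $G$ are the norm one groups of totally definite quaternion algebras. Let $p$ be a prime that is unramified in $F$, and assume that all places of $F$ above $p$ split in $E$. Let $L/\Q_p$ be a finite extension. We write $\cA$ for the space of continuous functions $G(F)\backslash G(\A_f)\to L$ that are invariant under some open subgroup of $G(\A_f^p)$, and $\til\cA$ for the analogous space for $\til G$.

Let $x$ be a system of Hecke eigenvalues in $\til\cA$, with eigenspace $\til\Pi$ and Galois representation $\rho:G_E\to\GL_n(L)$. Assume that $\rho$ is absolutely irreducible. The centralizer in $\PGL_n$ of the corresponding parameter for $G$ is the finite abelian group
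\[
\Gamma=\{\chi:G_E\to L^*\ :\ \chi^c=\chi^{-1},\ \rho\otimes\chi\cong\rho\}.
\]
It acts on $\til\Pi$ by twisting, and this action commutes with $G(\A_f)$.

\begin{Defn}[Definition \ref{packet}]
The \emph{global $p$-adic $L$-packet} of $x$ is the family $(\Pi_\eta)_{\eta\in\widehat\Gamma}$ of representations of $G(\A_f)$, where $\Pi_\eta$ is the $\eta$-isotypic part of $\til\Pi$.
\end{Defn}

Let $\cA[x]\subset\cA$ be the eigenspace for $x$ of those Hecke operators of $\til G$ that act on functions on $G$ (see Section \ref{sec2}). Its elements are eigenforms for the usual unramified Hecke operators of $G$. The additional operators separate parameters that are locally but not globally conjugate, as in \cite{Bla}; for $n=2$ and classical $x$ they are superfluous (Proposition \ref{usual}).

The adjoint representation of $\rho$ extends to $G_F$ and splits under $\Gamma$ as $\ad=\bigoplus\ad_\eta$. We call $x$ \emph{unobstructed} if $H^2(G_{F,S},\ad)=0$ for all large $S$. Put
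\[
h_\eta=\sum_{v\mid\infty}\dim\ad_\eta^{c_v=-1}.
\]
Consider a polynomial ring with $h_\eta$ variables of weight $\eta$ for each $\eta\in\widehat\Gamma$. Let $m_\eta$ be the number of monomials of weight $\eta$ that have no non-constant divisor of trivial weight.

\begin{thmn}[Theorem \ref{mainthm}]
If $x$ is unobstructed, then $\cA[x]$ has a canonical finite $G(\A_f)$-stable filtration, with first step $\Pi_1$, such that
\[
\gr\cA[x]\cong\bigoplus_{\eta\in\widehat\Gamma}\Pi_\eta^{\oplus m_\eta}.
\]
Here $m_1=1$, and $m_\eta\geq1$ for all $\eta$.
\end{thmn}

At classical points the result is unconditional under an irreducibility assumption, and the multiplicities have a closed form.

\begin{thmn}[Theorem \ref{classical}]
Assume that $x$ comes from an automorphic representation $\til\pi$ and that $\rho|_{G_{E(\zeta_{p^\infty})}}$ is absolutely irreducible. Then $x$ is unobstructed, $\Gamma\cong(\Z/2)^a$ for some $a\geq0$, and for $\eta\neq1$
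\[
m_\eta=\sum_{j=1}^{a}\frac{h^j}{j!}\prod_{i=1}^{j-1}(2^a-2^i),\qquad h=\frac{dn^2}{2^{a+1}}.
\]
All classical forms in $\cA[x]$ lie in $\Pi_1$. If $e\in C_c^\infty(G(\A_f^p),L)$ is an idempotent with $e\cdot\til\pi_f^p\neq0$, then $e\Pi_\eta$ is infinite-dimensional for every $\eta$.
\end{thmn}

For instance, the non-automorphic half of such a packet for an inner form of $\SL_2$ has $p$-adic multiplicity $[F:\Q]$. Non-classical points show further kinds of endoscopy. In Proposition \ref{octa} we find a point for $\mathrm{SU}(3)$ over $\Q$ with $\Gamma\cong\Z/3$ and multiplicities $1,5,5$.

The closest earlier results concern forms of finite slope for $\SL_2$. After \cite{Lud1} and \cite{Lud2}, Johansson and Ludwig \cite{JL} computed the eigenspaces at classical points of $\SL_2$-eigenvarieties over totally real fields. They proposed that eigenspaces should in general be fibres of a pushforward along the quotient by the centralizer of the parameter. They expected this to hold for completed cohomology too, and they mention results of Johansson and Newton which confirm it for $\SL_2/\Q$. Our first theorem proves this expectation for $G$ at unobstructed points. The idea of passing to $\til G$ and its twisting action is taken from \cite{JL}.

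The argument of \cite{JL} relies on a coherent sheaf being locally free. Completed homology is not finitely generated over the Hecke algebra, and we prove instead that it is flat at $x$ (Theorem \ref{flat}). As in the work of Gee and Newton \cite{GN}, flatness comes from an upper bound on the dimension of eigenspaces. The bound we need, for Banach representations with an infinitesimal character, was asked for by Dospinescu, Pa\v{s}k\=unas and Schraen \cite[Remark 6.2]{DPS2}, and Sorgdrager \cite{Sor} proved it for $\GL_2$ and $p>2$. We need it for all $n$, and give a proof in Section \ref{sec4}. It combines Sorgdrager's idea of taking symbols of Casimir elements with a lemma on pencils of nilpotent matrices.

We do not treat reducible $\rho$, and we do not claim that the $\Pi_\eta$ are determined by the local components of $\rho$.
\vspace{3mm}

\textbf{Notation}. We write $\A_f$ for the finite adeles of $F$, and $F_p=F\otimes\Q_p$, so that $\til G(F_p)\cong\GL_n(F_p)$. Let $Z$ be the centre of $\til G$ and $T=\mathrm U(1)$ the target of $\det$. Let $\cO$, $\varpi$ and $k$ be the ring of integers, a uniformizer and the residue field of $L$. We fix an isomorphism $\overline L\cong\C$ and enlarge $L$ whenever convenient; all constructions commute with this. The letters $c$ and $c_v$ denote complex conjugations. We put
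\[
N^{\pm}=dn(n\pm1)/2,\qquad\text{so that}\quad N^++N^-=\dim\til G(F_p).
\]

\section{Completed cohomology and a $p$-adic Labesse--Langlands transfer}\label{sec2}
Fix a lattice in $V$. A \emph{level} is a pair $(S,\til K)$. Here $S$ is a finite set of finite places of $F$ containing those above $p$ and those ramified in $E$, and $\til K=\prod_{v\nmid p}\til K_v$ is compact open in $\til G(\A_f^p)$. For $v\notin S$ we require that the lattice is self-dual at $v$ and that $\til K_v$ is its stabilizer. A level is made smaller by enlarging $S$ and shrinking $\til K$. Put $K=\til K\cap G(\A_f^p)$ and
\[
\til\cX=\til G(F)\backslash\til G(\A_f)/\til K,\qquad \cX=G(F)\backslash G(\A_f)/K.
\]
Then $\til\cA^{\til K}$ and $\cA^K$ are the Banach spaces of continuous functions on these compact sets.

Let $H=1+p^jM_n(\cO_F\otimes\Z_p)$ with $j\geq2$, and put $\Lambda=\cO[[H]]$ and $\Lambda_L=\Lambda[1/p]$. The torsion-free group $H$ acts on $\til\cX$ with finite stabilizers and finitely many orbits. So the dual $M$ of $\til\cA^{\til K}$ is a finite free $\Lambda_L$-module. Duality is an exact anti-equivalence between admissible Banach representations of $H$ and finitely generated $\Lambda_L$-modules \cite{ST1}.

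The \emph{classical} forms are the locally algebraic vectors. In $\til\cA$ they are, after extension of scalars, the direct sum of the spaces $W\otimes\til\pi_f$, where $\til\pi$ is automorphic and $W$ is the algebraic representation determined by $\til\pi_\infty$ \cite[\S3.2]{Eme}. In particular the unramified Hecke operators act semisimply on them.

Let $\til\cH$ be the tensor product of $\cO[Z(F_p)]$ and the spherical Hecke algebras of $\til G$ at the places $v\notin S$ that split in $E$. Let $\T$ be the closure of its image in the compact ring of $\Lambda$-endomorphisms of the $\cO$-valued measures on $\til\cX$. This is a finite product of local rings, and it is the inverse limit of the reduced Hecke algebras of the finite sets $\til\cX/H$. Put $\T_L=\T[1/p]$.

Every automorphic representation of $\til G$ has a base change to $\GL_n/E$ (\cite[Corollaire 5.3]{Lab}, \cite{Shi}). It therefore has a Galois representation, which is de Rham with distinct Hodge--Tate weights given by the infinitesimal character \cite[Theorem 2.1.1]{BLGGT}. By \cite[Example 2.32]{Che} these glue to a continuous $n$-dimensional determinant $D$ of $G_{E,S}$ over $\T$, with
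\[
D^c=D^\vee\otimes\chi_{\mathrm{cyc}}^{1-n},
\]
whose characteristic polynomials at Frobenius elements of split places are the Hecke polynomials. By Chebotarev's theorem and Hilbert 90, the uniformizers at split places generate a dense subgroup of $Z(F)\backslash Z(\A_f)/(Z(\A_f^p)\cap\til K)$. Hence the coefficients of $D$ generate $\T$ topologically, and $\T$ does not change if finitely many places are omitted. It follows that $\T$ is Noetherian \cite[Proposition 3.7]{Che}.

An \emph{eigensystem} is a homomorphism $x:\T_L\to L$ with non-zero eigenspace in $\til\cA^{\til K}$. It defines an eigensystem at each smaller level. From now on we fix $x$ and assume that its Galois representation $\rho$ is absolutely irreducible. Let $\fp=\ker x$, and let $(R,\fm)$ be the completion of $\T_L$ at $\fp$. We write $\til\Pi^{\til K}\subset\til\cA_x^{\til K}$ for the subspaces of $\til\cA^{\til K}$ killed by $\fp$ and by a power of $\fp$ respectively. Their unions over all levels are $\til\Pi\subset\til\cA_x$.

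A finite order character $\chi$ of $G_E$ with $\chi^c=\chi^{-1}$ is, as a Hecke character, trivial on norms and at infinity, hence on $\A_F^*$. So it is the same thing as a finite order character of $T(F)\backslash T(\A_f)$. It acts on $\til\cA$ by multiplication by $\chi\circ\det$, and we normalize the identification so that this twists Galois representations by $\chi$. The elements of $\Gamma$ have order dividing $n$ and are unramified outside $S$, so $\Gamma$ is finite. It acts on $\til\Pi$ and on $\til\cA_x$. We only consider levels for which $\Gamma$ is trivial on $\det\til K$, and we take $H$ so small that the characters we use are trivial on $\det H$. Then $\Gamma$ also acts on $R$, by conjugation.

\begin{defn}\label{packet}
For $\eta\in\widehat\Gamma$ let $\Pi_\eta$ be the $\eta$-isotypic part of $\til\Pi$. The family $(\Pi_\eta)$ of representations of $G(\A_f)$ is the \emph{global $p$-adic $L$-packet} of $x$.
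\end{defn}

As in the classical theory, the sum of the $\Pi_\eta$ is the restriction of $\til\Pi$ to $G(\A_f)$, and $\til G(\A_f)$ permutes them transitively.

Consider the compact group $\cC=T(F)\backslash T(\A_f)/\det\til K$. The fibre of $\det:\til\cX\to\cC$ over $1$ is $\cX$, because $\til G(F)\to T(F)$ is onto and $T(F)\cap\det\til K=1$. The algebra $\til\cH$ is graded by $\cC$: a double coset $\til K_vg\til K_v$ has degree $\det g$, and $z\in Z(F_p)$ has degree $z^n$. Let $\cH^+$ be the part of degree $1$. For $t\in\cH^+$ the restriction of $tf$ to $\cX$ depends only on that of $f$, so $\cH^+$ acts on $\cA^K$. It contains the spherical Hecke algebras of $G$ at the split places outside $S$.

\begin{defn}
Let $\cA^K[x]$ be the subspace of $\cA^K$ on which $\cH^+$ acts through $x$. These spaces grow as the level shrinks, and $\cA[x]$ is their union.
\end{defn}

\begin{prop}\label{transfer}
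Restriction of functions is an isomorphism
\[
\big(\til\cA_x^{\til K}[\fm^\Gamma]\big)^\Gamma\xrightarrow{\ \sim\ }\cA^K[x].
\]
\end{prop}
\begin{proof}
Let $Z_0\subset Z(F_p)$ be a torsion-free compact open subgroup. As $T(F)$ meets compact subgroups of $T(\A_f)$ in finite groups, $z\mapsto z^n$ maps $Z_0$ isomorphically onto an open subgroup $\cC_0\subset\cC$. Thus $\det^{-1}(\cC_0)=\cX\times Z_0$. Let $\Delta\supset\Gamma$ be the character group of $\cC/\cC_0$. It acts on $\til\cA^{\til K}$ by twisting and on $\T$ by conjugation.

The $\Delta$-invariant functions are those supported on $\cX\times Z_0$. The algebra $\til\cH^\Delta$ is generated by $\cH^+$ and $Z_0$, and by averaging its closure contains $|\Delta|\cdot\T^\Delta$. So if $\fq=\fp\cap\T_L^\Delta$, restriction identifies $(\til\cA^{\til K}[\fq])^\Delta$ with $\cA^K[x]$.

The primes of $\T_L$ above $\fq$ are the $\Delta$-conjugates of $\fp$, and the stabilizer of $\fp$ is $\Gamma$. Therefore
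\[
\til\cA^{\til K}[\fq]=\bigoplus_{\chi\in\Delta/\Gamma}\chi\cdot\til\cA_x^{\til K}[\fq].
\]
Taking $\Delta$-invariants in the surjection $\T_L\to\prod_{\Delta/\Gamma}\T_L/\chi(\fp)^i$ shows that $\fq$ maps onto $(\fm/\fm^i)^\Gamma$ for all $i$. Hence $\til\cA_x^{\til K}[\fq]=\til\cA_x^{\til K}[\fm^\Gamma]$. The map $f\mapsto\sum_{\Delta/\Gamma}\chi f$ identifies the $\Gamma$-invariants of this space with $(\til\cA^{\til K}[\fq])^\Delta$, and on $\cX$ it is multiplication by $[\Delta:\Gamma]$.
\end{proof}

\section{Tangent spaces at endoscopic points}
Let $c\in G_F$ be a complex conjugation. There is a bilinear form on $L^n$, symmetric or alternating, whose adjoint involution satisfies
\[
\rho(cgc)=\chi_{\mathrm{cyc}}^{1-n}(g)\,(\rho(g)^*)^{-1}.
\]
We extend the conjugation action of $G_E$ on $\ad=M_n(L)$ to $G_F$ by letting $c$ act as $u\mapsto-u^*$. Then $H^0(G_F,\ad)=0$. The space $\ad^{c=-1}$ has dimension $n(n+1)/2$ if the form is symmetric and $n(n-1)/2$ otherwise.

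For $\chi\in\Gamma$ choose a matrix $s_\chi$ with $s_\chi^{-1}\rho s_\chi=\chi\rho$, and let $\chi$ act on $\ad$ by $u\mapsto s_\chi us_\chi^{-1}$. Since $\chi^c=\chi^{-1}$, the matrix $(s_\chi^*)^{-1}$ is proportional to $s_\chi$, so this action commutes with $G_F$. For $\chi\neq1$ the matrix $s_\chi$ is conjugate to a non-trivial multiple of itself, so $\chi$ has trace $\tr(s_\chi)\tr(s_\chi^{-1})=0$ on $\ad$. Hence
\begin{equation}\label{dimad}
\dim\ad_\eta=n^2/|\Gamma|\quad\text{for all }\eta\in\widehat\Gamma.
\end{equation}
The trace form puts $\ad_\eta$ and $\ad_{\eta^{-1}}$ in duality. In particular $h_\eta=h_{\eta^{-1}}$.

\begin{lem}\label{tangent}
There is a $\Gamma$-equivariant injection $(\fm/\fm^2)^*\hookrightarrow H^1(G_{F,S},\ad)$. Moreover
\[
\dim H^1(G_{F,S},\ad_\eta)=h_\eta+\dim H^2(G_{F,S},\ad_\eta),\qquad\sum_\eta h_\eta\leq N^+.
\]
\end{lem}
\begin{proof}
A tangent vector gives a continuous determinant over $L[\epsilon]$, and is determined by it. As $\rho$ is absolutely irreducible, this determinant comes from a unique deformation $(1+\epsilon u)\rho$ \cite[Theorem 2.22]{Che}. The conjugate self-duality of $D$ says that the class of $u$ lies in $H^1(G_{E,S},\ad)^{c}=H^1(G_{F,S},\ad)$. Twisting by $\chi$ replaces $u$ by $s_\chi us_\chi^{-1}$. The remaining assertions follow from the global Euler characteristic formula and the dimensions given above.
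\end{proof}

\begin{prop}\label{clpt}
Assume that $x$ comes from an automorphic representation and that $\rho|_{G_{E(\zeta_{p^\infty})}}$ is absolutely irreducible. Then $x$ is unobstructed, $\Gamma$ is killed by $2$, the $s_\chi$ commute, and $h_\eta=dn^2/(2|\Gamma|)$ for $\eta\neq1$.
\end{prop}
\begin{proof}
The base change $\Sigma$ to $\GL_n/E$ is cuspidal, as $\rho$ is irreducible. If $\chi\in\Gamma$, then $\Sigma\otimes\chi\cong\Sigma$. So $\Sigma$ is automorphically induced from a cuspidal representation $\sigma$ over the field $E_\chi$ cut out by $\chi$ (\cite[Chapter 3]{AC}, \cite{Hen}). The infinity type of $\Sigma$ at an embedding of $E$ has no repeated entry, and is the union of the infinity types of $\sigma$ at the embeddings above it. Thus $\sigma$ is regular algebraic up to a twist by a power of $|\det|$, and its infinity types at those embeddings are distinct. By Clozel's purity lemma, the infinity type of such a representation at an embedding depends only on its restriction to the maximal CM subfield \cite[\S2.4]{Pat}. Hence $E_\chi$ is a CM field. Then $c$ is central in $\operatorname{Gal}(E_\chi/F)$, and $\chi=\chi^c=\chi^{-1}$.

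For the vanishing of $H^2$ we follow Allen \cite{All}. We use three known results. The Bloch--Kato Selmer group $H^1_f(F,\ad)$ vanishes under our irreducibility assumption \cite[Theorem 1]{Tho}. The bilinear forms above are symmetric \cite{BC}, so $\sum h_\eta=N^+$. The Weil--Deligne representations of $\rho$ are pure at all finite places \cite{Car1,Car2}, so $H^0(F_v,\ad(1))=0$ and hence $H^2(F_v,\ad)=0$.

By the local Euler characteristic formula, $H^1(F_v,\ad_\eta)/H^1_f$ vanishes for $v\nmid p$ and has the dimension of $\Fil^0D_{\mathrm{dR}}(\ad_\eta|_{G_{F_v}})$ for $v\mid p$. Therefore
\begin{equation}\label{ineq}
h_\eta+\dim H^2(G_{F,S},\ad_\eta)\leq\sum_{v\mid p}\dim_L\Fil^0D_{\mathrm{dR}}(\ad_\eta|_{G_{F_v}}).
\end{equation}
As the Hodge--Tate weights of $\rho$ are distinct, the right-hand sides add up to $N^+$. So $H^2(G_{F,S},\ad)=0$, and \eqref{ineq} is an equality.

The $s_\chi$ commute with an open subgroup of $G_{F_v}$, so they preserve each line of the Hodge--Tate decomposition of $\rho$. They therefore commute with each other and act trivially on the weight zero part of $\ad$. For $\eta\neq1$ the representation $\ad_\eta$ thus has no Hodge--Tate weight zero, and it is self-dual since $\eta^2=1$. The right-hand side of \eqref{ineq} is then $\frac d2\dim\ad_\eta$.
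\end{proof}

\section{Dimensions of eigenspaces}\label{sec4}
For a field $\K$ write $\fg(\K)=M_n(\K)^d$. Let $\fn$ be the subalgebra of strictly upper triangular elements, $\fz(u)$ the centralizer of $u$ in $\fg$, and $\tr$ the sum of the $d$ traces. The following lemma is in the spirit of Laumon's theorem that the global nilpotent cone is isotropic \cite{Lau}.

\begin{lem}\label{pencil}
Let $\K$ be a field extension of $\overline k$, generated by the entries of an element $A\in\fg(\K)$. Let $B\in\fg(\K^p)$. Assume that $B+sA$ is nilpotent over $\K(s)$ and that $\dim\fz(A)=\dim\fz(B)$. Then $\K$ has transcendence degree at most $N^-$ over $\overline k$.
\end{lem}
\begin{proof}
Let $\mathcal T$ be the $\K$-vector space of derivations of $\K/\overline k$. We must bound its dimension. The map $\delta\mapsto\delta A$ is injective on $\mathcal T$. Conjugating $A$ and $B$ by an element of $\GL_n(\K^p)^d$ preserves this property, so we may assume that $B\in\fg(\overline k)$ is in Jordan form.

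For a nilpotent element $u$ of $\fg$ over any extension of $\overline k$, choose $g$ with $g^{-1}ug\in\fn$ and define a differential form
\[
\lambda_u=\tr(u\cdot dg\cdot g^{-1}).
\]
Replacing $g$ by $gb$ with $b$ upper triangular adds $\tr(g^{-1}ug\cdot db\cdot b^{-1})=0$. By the Bruhat decomposition, any two choices of $g$ can be modified in this way so that they differ on the right by a permutation matrix. So $\lambda_u$ does not depend on $g$. Clearly $\lambda_B=0$.

Now take $u=B+sA$ and extend $\delta\in\mathcal T$ to $\K(s)$ by $\delta s=0$. At any closed point of $\mathbb P^1_\K$ we can choose $g$ invertible over the local ring, and $\delta$ preserves this ring. So the rational function $\lambda_u(\delta)$ is a polynomial in $s$ of degree at most one. Its constant term is $\lambda_B(\delta)=0$ and its coefficient of $s$ is $\lambda_A(\delta)$. In the same way $\lambda_u(\partial_s)$ is regular on $\mathbb A^1$, and it vanishes at $\infty$ because $\partial_s$ has a double zero there. Thus
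\begin{equation}\label{lambda}
\lambda_u(\delta)=s\lambda_A(\delta),\qquad\lambda_u(\partial_s)=0.
\end{equation}

At $s=0$ write $g=(1+sy+O(s^2))g_0$. Then $B$ and $\nu=A+[B,y]$ lie in $g_0\fn g_0^{-1}$. The second equation in \eqref{lambda} gives $\tr(By)=0$. With $\theta=\delta g_0\cdot g_0^{-1}$ we have
\[
\delta g\cdot g^{-1}=\theta+s(\delta y+[y,\theta])+O(s^2).
\]
So the first equation gives
\[
\lambda_A(\delta)=\tr(A\theta)+\delta\tr(By)+\tr(B[y,\theta])=\tr(\nu\theta),
\]
that is, $\lambda_A=\lambda_\nu$. The flag defined by $g_0$ is a $\K$-point of the Springer fibre of $B$, which is a variety over $\overline k$ of dimension $q=\frac12(\dim\fz(B)-dn)$ \cite{Spa}. We can therefore compute $\lambda_\nu$ using a matrix with entries in a subfield of transcendence degree at most $q$. Choosing a separating transcendence basis of this subfield, we get $\lambda_A=\sum_{i\leq q}a_i\,df_i$ with $a_i,f_i\in\K$. Hence the $2$-form $d\lambda_A$ vanishes on $\mathcal T_0=\{\delta:\delta f_i=0\text{ for all }i\}$, which has codimension at most $q$ in $\mathcal T$.

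On the other hand, write $A=\gamma A_0\gamma^{-1}$ with $A_0\in\fn(\overline k)$, and put $\theta_\delta=\gamma^{-1}\delta\gamma$. Since $\delta A=\gamma[\theta_\delta,A_0]\gamma^{-1}$, the map $\delta\mapsto\theta_\delta$ embeds $\mathcal T$ in $\fg/\fz(A_0)$. We have $\lambda_A(\delta)=\tr(A_0\theta_\delta)$, so
\[
d\lambda_A(\delta,\delta')=-\tr(A_0[\theta_\delta,\theta_{\delta'}]).
\]
The alternating form $\tr(A_0[\cdot,\cdot])$ is non-degenerate on $\fg/\fz(A_0)$. It follows that $\dim\mathcal T_0\leq\frac12(dn^2-\dim\fz(A))$. Adding $q$ gives $\dim\mathcal T\leq N^-$.
\end{proof}

We recall some facts from \cite[\S4]{ST2}. Let $(\partial_i)$ be a $\Z_p$-basis of $\mathfrak h=\log H$ and put $b_i=\exp(\partial_i)-1\in\Lambda$. For $r\in p^\Q$ close to $1$ and less than $1$, let $D_r$ be the completion of $\Lambda_L$ for the norm
\[
\Big\|\sum d_\alpha b^\alpha\Big\|=\max|d_\alpha|r^{|\alpha|}.
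\]
This norm is multiplicative, and $D_r$ is Noetherian and flat over $\Lambda_L$. Writing $\sigma$ for principal symbols, $\gr D_r$ is the commutative ring $k[\varepsilon^{\pm1}][X]$, where $\varepsilon=\sigma(\varpi)$ and $X=(X_i)$, $X_i=\sigma(b_i)$. The algebra of locally analytic distributions on $H$ is $\varprojlim D_r$. It contains the enveloping algebra of $\mathfrak h\otimes L$, with $\partial_i=\log(1+b_i)$. Let $\mathcal Z$ be the centre of this enveloping algebra. The \emph{grade} of a finitely generated $\Lambda_L$-module $Q$ is the least $i$ with $\Ext^i_{\Lambda_L}(Q,\Lambda_L)\neq0$, and its \emph{dimension} is $dn^2$ minus its grade.

\begin{prop}\label{bound}
Let $Q$ be a finitely generated $\Lambda_L$-module. Assume that $\mathcal Z$ acts on $D_r\otimes Q$ through a fixed character $\zeta$ for all $r$ close to $1$. Then $Q$ has grade at least $N^+$.
\end{prop}
\begin{proof}
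Choose a lattice $Q^\circ=\Lambda^m/I$ in $Q$. The graded ring of $\Omega=\Lambda/\varpi$ for its maximal ideal is $k[X]$. Let $J\subset k[X]^m$ be the graded module of the image of $I$ in $\Omega^m$.

\textbf{Claim}: For $r$ close to $1$, the symbol of every non-zero element of $D_rI$ lies in $J[\varepsilon^{\pm1}]$ (cf.\ \cite[\S5]{Sor}).

As $I[1/p]$ is dense in $D_rI$, it is enough to treat $f\in I$. Choose $f_1,\dots,f_l\in I$ such that the leading forms of their reductions generate $J$. For $r$ close to $1$ these forms are the symbols $\sigma(f_i)$. Choose a set of monomials that is a basis of $k[X]^m/J$, and let $U\subset\Lambda^m$ consist of the series in the $b_i$ that involve only these monomials. Then $U\cap I=0$. Indeed, as $Q^\circ$ is torsion-free, a non-zero element of $U\cap I$ could be taken non-zero modulo $\varpi$, and its leading form would lie in $J$.

Since $k[\varepsilon][X]^m=J[\varepsilon]\oplus\gr U$, we can write $f=\sum a_if_i+u+f'$ with $a_i\in\Lambda$, $u\in U$ and $\|f'\|<\|f\|$, where each of $a_if_i$ and $u$ is zero or has norm $\|f\|$. Repeat this with $f'$, and so on. The norms that occur lie in a discrete subgroup of $\mathbb R_{>0}$, so the process converges. It gives $f\in I+u+u'$ with $u'\in U$ and $\|u'\|<\|f\|$. Then $u+u'\in U\cap I=0$, so $u=0$. This proves the claim.

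Now take $r=p^{-1/(p^\ell(p-1))}$ with $\ell$ large. The largest terms of $\log(1+b_i)$ are those of degrees $p^\ell$ and $p^{\ell+1}$. Both have norm $p^{\ell-1/(p-1)}$. With $t=\sigma(p)^{-1}$ we get
\[
\sigma(\partial_i)=t^\ell\big(X_i^{p^\ell}+tX_i^{p^{\ell+1}}\big).
\]
Let $P\in\operatorname{Sym}^j\mathfrak h$ be invariant, with reduction $\overline P$ modulo $p$ and symmetrization $z\in\mathcal Z$. Then $z-\zeta(z)$ is the sum of the ordered polynomial $P(\partial)$ and a polynomial of smaller degree in the $\partial_i$, which does not depend on $\ell$. As $\|\partial_i\|\to\infty$ with $\ell$, the element
\[
t^{j\ell}\,\overline P\big(X^{p^\ell}+tX^{p^{\ell+1}}\big)
\]
is, for large $\ell$, either zero or the symbol of $z-\zeta(z)$. By the claim, its coefficients as a polynomial in $t$ annihilate $k[X]^m/J$. They are the $p^\ell$-th powers of the coefficients of $\overline P(X+tX^p)$.

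Since $p$ is unramified in $F$, the trace form identifies the dual of $\mathfrak h$ with $M_n(\cO_F\otimes\Z_p)$. It thus identifies $\operatorname{Spec}\overline k[X]$ with $\fg$ over $\overline k$. The map $\Phi:X\mapsto X^p$ raises the matrix entries to the $p$-th power and permutes the $d$ factors. Let $P$ run through the coordinates, in a basis of $\cO_F\otimes\Z_p$, of the coefficients of the characteristic polynomial. We find that $A+t\Phi(A)$ is nilpotent for every point $A$ of the support of $k[X]^m/J$. Apply Lemma \ref{pencil} to the generic point $A$ of each component over $\overline k$, with $B=\Phi(A)$. It shows that the support has codimension at least $N^+$.

The graded module of an $\Ext$ group is a subquotient of the $\Ext$ group of the graded modules. So $\Ext^i_\Lambda(Q^\circ,\Omega)=\Ext^i_\Omega(Q^\circ/\varpi,\Omega)$ vanishes for $i<N^+$. By Nakayama's lemma so does $\Ext^i_\Lambda(Q^\circ,\Lambda)$.
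\end{proof}

For eigenspaces the next lemma is due to \cite{DPS1} and \cite{PQ}. We need it for subquotients, and adapt their argument.

\begin{lem}\label{inf}
There is a character $\zeta_x$ of $\mathcal Z$ with the following property. If $Q$ is a subquotient of the $\Lambda_L\otimes\T$-module $M^m$ and $\fp Q=0$, then $\mathcal Z$ acts on $D_r\otimes Q$ through $\zeta_x$ for all $r$ close to $1$.
\end{lem}
\begin{proof}
Replace $\T$ by the local factor through which $x$ factors, and $M$ by the corresponding summand, which is again free. Write $\T$ as a quotient of $\cO[[u_1,\dots,u_l]]$. The $u_i$ act by commuting topologically nilpotent matrices over $\Lambda$, so their spectral radii over $D_r$ are less than $1$. Hence the ring $\mathcal R$ of rigid functions on the open unit polydisc acts on $D_r\otimes M$, compatibly in $r$.

By \cite[Theorem 1.1]{PQ} for $\GL_n$, the coefficients of the Sen polynomials of the specializations of $D$ are rigid functions on the generic fibre of $\operatorname{Spf}\T$. They extend to the polydisc. So for $z\in\mathcal Z$ there is an $f_z\in\mathcal R$ whose value at each classical point is the scalar by which $z$ acts on the dual of the corresponding classical forms.

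The endomorphism $z-f_z$ is given by a matrix of locally analytic distributions on $H$. For an algebraic representation $W$, viewed as a right module, $W\otimes_\Lambda M$ is dual to a space of classical forms. As $\T_L$ acts semisimply on it, $z-f_z$ induces zero there. So the entries of the matrix vanish on all polynomial functions on $H$. These are dense in the locally analytic functions, by Mahler expansions in the matrix coordinates. Hence $z=f_z$.

By flatness $D_r\otimes Q$ is a subquotient of $D_r\otimes M^m$. Submodules of the latter are closed, so those stable under the $u_i$ are stable under $\mathcal R$. Finally $f_z-f_z(x)$ lies in the ideal of $\mathcal R$ generated by the $u_i-x(u_i)$, and these kill $Q$.
\end{proof}

\begin{thm}\label{flat}
Let $x$ be unobstructed and $S$ large. Then $R$ is a power series ring over $L$ in $N^+$ variables, and $M/\fp^iM$ is free over $R/\fm^i$ for all $i$. If $t_1,\dots,t_{N^+}\in\fp$ generate $\fm$, their Koszul complex on $M_\fp$ is a resolution of $M/\fp M$. Every non-zero direct summand of $M/\fp M$ has dimension $N^-$.
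\end{thm}
\begin{proof}
Write $N=N^+$. By Lemma \ref{tangent} there are $t_1,\dots,t_N\in\fp$ that generate $\fm$. Let $\mathcal K$ be their Koszul complex on $M$ and $\mathcal K^\vee$ its $\Lambda_L$-dual. The modules $H_j(\mathcal K)$ and $H^j(\mathcal K^\vee)$ are modules over $\T_L/(t_1,\dots,t_N)$, and this ring has $\T_L/\fp$ as a direct factor. So their localizations at $\fp$ are direct summands killed by $\fp$. By Lemma \ref{inf} and Proposition \ref{bound}, each $H_j(\mathcal K)_\fp$ has grade at least $N$.

There are $\T_L$-equivariant spectral sequences
\[
\Ext^i(H_j(\mathcal K),\Lambda_L)\Rightarrow H^{i+j}(\mathcal K^\vee),\qquad
\Ext^i(H^j(\mathcal K^\vee),\Lambda_L)\Rightarrow H_{j-i}(\mathcal K),
\]
which we localize at $\fp$. As $\mathcal K^\vee$ lives in degrees $0,\dots,N$, the first shows that $H^j(\mathcal K^\vee)_\fp=0$ for $j\neq N$ and that $H^N(\mathcal K^\vee)_\fp=\Ext^N(M/\fp M,\Lambda_L)$. This module has grade at least $N$, because $\Lambda$ is Auslander regular \cite{Ven}. The second sequence now gives $H_j(\mathcal K)_\fp=0$ for $j>0$. Returning to the first, $\Ext^i(M/\fp M,\Lambda_L)$ vanishes for $i\neq N$. This gives the last assertion.

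Let $L[Y]=L[Y_1,\dots,Y_N]$ act through the $t_j$. We have shown that $\Tor_1^{L[Y]}(M_\fp,L)=0$. By the flatness criterion for nilpotent ideals, $M/\fp^iM$ is free over $L[Y]/(Y)^i$. It is non-zero, so the surjection $L[Y]/(Y)^i\to R/\fm^i$ is injective.
\end{proof}

\section{Multiplicities of $L$-indistinguishable forms}
Recall that $m_\eta$ counts the monomials of weight $\eta$ with no non-constant divisor of trivial weight, in a polynomial ring with $h_\theta$ variables of each weight $\theta\in\widehat\Gamma$.

\begin{thm}\label{mainthm}
Let $x$ be unobstructed. Then $\cA[x]$ has a canonical finite increasing filtration by $G(\A_f)$-subrepresentations, with $\Fil_0\cong\Pi_1$ and
\[
\gr\cA[x]\cong\bigoplus_{\eta\in\widehat\Gamma}\Pi_\eta^{\oplus m_\eta}.
\]
The monomials of degree $i$ account for $\gr_i$. We have $m_1=1$, and $m_\eta\geq1$ for all $\eta$.
\end{thm}
\begin{proof}
The ring $R$ at a smaller level maps onto the ring $R$ at a given level. By Theorem \ref{flat} this map is an isomorphism once the levels are small. So a single ring $R$ acts on $\til\cA_x$. Its action commutes with $\til G(\A_f)$, as $R/\fm^i$ is generated by the Hecke operators outside any finite set of places. Put $C=R/\fm^\Gamma R$, a finite-dimensional algebra. Proposition \ref{transfer} gives a $G(\A_f)$-equivariant isomorphism
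\[
\cA[x]\cong\Hom_R(C,\til\cA_x)^\Gamma.
\]
Define $\Fil_i=\Hom_R(C/\fm^{i+1}C,\til\cA_x)^\Gamma$.

For an $R$-module $Q$ of finite length, $\Hom_R(Q,\til\cA_x^{\til K})$ is the Banach representation dual to $M\otimes_{\T_L}Q$. By Theorem \ref{flat} it is an exact functor of $Q$. Passing to the union over all levels and taking $\Gamma$-invariants are exact too. So with $C_i=\fm^iC/\fm^{i+1}C$ we get
\[
\gr_i\cA[x]\cong\Hom_L(C_i,\til\Pi)^\Gamma=\bigoplus_\eta\Hom_L(C_{i,\eta},\Pi_\eta).
\]

Since $\dim\fm/\fm^2=N^+$, the injection in Lemma \ref{tangent} is bijective and $\sum h_\eta=N^+$. We can thus choose the variables of $R$ to be eigenvectors for $\Gamma$, with $h_{\eta^{-1}}=h_\eta$ of weight $\eta$. The ideal $\fm^\Gamma R$ is generated by the non-constant monomials of trivial weight. The monomials not divisible by any of these form a basis of $C$. This proves the formula, and that $m_1=1$.

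As $\sum h_\eta=N^+$, each $\ad^{c_v=-1}$ has dimension $n(n+1)/2$. By \eqref{dimad}, the fixed space in $\ad$ of an element $\chi\neq1$ has dimension at most $n^2/2$. So $\Gamma$ acts faithfully on $\ad^{c_v=-1}$, and the weights of the variables generate $\widehat\Gamma$. There is therefore a monomial of any given weight, and one of least degree has no non-constant divisor of trivial weight.
\end{proof}

\begin{thm}\label{classical}
Let $x$ come from an automorphic representation $\til\pi$, and assume that $\rho|_{G_{E(\zeta_{p^\infty})}}$ is absolutely irreducible. Then Theorem \ref{mainthm} applies, and $\Gamma\cong(\Z/2)^a$ for some $a\geq 0$.
\begin{enumerate}
\item With $h=dn^2/2^{a+1}$, we have $m_\eta=\sum_{j=1}^{a}\frac{h^j}{j!}\prod_{i=1}^{j-1}(2^a-2^i)$ for $\eta\neq1$.
\item Every classical form in $\cA[x]$ lies in $\Fil_0$.
\item Let $e\in C_c^\infty(G(\A_f^p),L)$ be an idempotent with $e\cdot\til\pi^p_f\neq0$. At all small levels, $e\Pi_\eta^{\til K}$ is non-zero for every $\eta$, and its dual has dimension $N^-$ over $\Lambda_L$.
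\end{enumerate}
\end{thm}
\begin{proof}
The first assertion and the equality $h_\eta=h$ for $\eta\ne1$ are Proposition \ref{clpt}.

(1) A monomial has no non-constant divisor of trivial weight exactly when the weights of its factors are linearly independent over $\mathbb F_2$. There are $\frac1{j!}\prod_{i=0}^{j-1}(2^a-2^i)$ independent subsets of $\widehat\Gamma$ of size $j$, and each gives $h^j$ monomials. By symmetry under $\GL_a(\mathbb F_2)$, the total weights are equally distributed among the $2^a-1$ non-trivial characters.

(2) Let $W$ be the weight of $\til\pi$. By the proof of Proposition \ref{transfer}, a classical form in $\cA[x]$ corresponds to some $f\in\til\cA_x$ which is locally algebraic for $G(F_p)$ and an eigenvector for $Z_0$. For small $H$ it generates a finite-dimensional semisimple representation of $H$. Lemma \ref{inf}, applied to the $\fp^iM/\fp^{i+1}M$, shows that its constituents have the infinitesimal character of $W$. So $f$ is classical for $\til G$. The Hecke operators act semisimply on such forms, so $\fp f=0$.

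(3) At a small level $e$ is the unit of the spherical Hecke algebra outside $S$, and is invariant under conjugation by $\til K$. So it acts on $M$ and commutes with $\T$, $\Gamma$ and $H$. For $\til K$ and $H$ small, $U=(W\otimes_\Lambda eM)_\fp$ is dual to a non-zero space of classical forms, and $\fp U=0$. Choose the $t_j$ of Theorem \ref{flat} to be eigenvectors for $\Gamma$. Their Koszul complex on $eM_\fp$ is a resolution of $eM/\fp eM$ by flat $\Lambda_L$-modules. After tensoring with $W$ its differentials vanish. This gives a $\Gamma$-equivariant isomorphism
\[
\Tor_1^{\Lambda_L}(W,eM/\fp eM)\cong\fm/\fm^2\otimes_LU.
\]
Every character of $\Gamma$ occurs in $\fm/\fm^2$, since $h>0$ and the scalars contribute to $h_1$. So every isotypic part of $eM/\fp eM$ is non-zero. These parts are the duals of the $e\Pi_\eta^{\til K}$, and Theorem \ref{flat} gives their dimension.
\end{proof}

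\section{Consequences}
Until Proposition \ref{octa} we let $x$ be as in Theorem \ref{classical}. The classical forms in $\til\Pi$ make up a representation $W\otimes\bigoplus\til\pi_f$. We call the irreducible constituents $\pi_f$ of $\bigoplus\til\pi_f|_{G(\A_f)}$ the \emph{members} of the classical packet. By part (2) of the theorem, those that are realized by classical forms in $\cA[x]$ are those that occur in $\Pi_1$. We call them \emph{automorphic}. The phenomenon of \cite{Lud1} then takes the following general form.

\begin{corollary}
Let $e\in C_c^\infty(G(\A_f^p),L)$ be an idempotent that kills all automorphic members of the packet, but not all members. Then $e\cA[x]$ is infinite-dimensional and contains no non-zero classical form. If a non-automorphic member $\pi_f$ has multiplicity $\mu$ in $\bigoplus\til\pi_f$, then $W\otimes\pi_f$ occurs exactly $m\mu$ times as a subrepresentation of $\gr\cA[x]$, where $m$ is the number in Theorem \ref{classical}(1).
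\end{corollary}
\begin{proof}
The first assertion follows from parts (2) and (3) of Theorem \ref{classical}. For the second, all copies of $W\otimes\pi_f$ lie in the sum of the $\Pi_\eta$ with $\eta\neq1$, and each of these occurs $m$ times.
\end{proof}

Next we compare $\cH^+$ with the usual Hecke algebra $\cH$, the tensor product of the spherical Hecke algebras of $G$ at all $v\notin S$. Let $v\notin S$ be inert and $w$ the place above it. Then $G$ and $\til G$ have the same spherical Hecke algebra at $v$, and base change maps that of $\GL_n(E_w)$ onto it \cite{Min}. Since classical forms are dense, it acts through the subalgebra of $\T_L$ generated by the coefficients of the characteristic polynomial of $\Frob_w$. It commutes with twisting. So in the notation of the proof of Proposition \ref{transfer}, $\cH$ acts through $\T_L^\Delta$, and it acts on $\cA^K[x]$ through $x$.

\begin{prop}\label{usual}
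Let $E'/E$ be the extension cut out by $\Gamma$, and assume that $\tr\rho$ is non-zero on a dense subset of $G_{E'}$. Then every $\cH$-eigenform that is a generalized $\cH^+$-eigenform for $x$ lies in $\cA[x]$. If $n=2$, the assumption holds, and $\cA[x]$ consists of all forms in $\cA$ on which $\cH$ acts through $x$ for some $S$.
\end{prop}
\begin{proof}
As in Proposition \ref{transfer}, such a form is the restriction of an element of $\til\cA_x^\Gamma$ killed by the ideal $\mathfrak a\subset R$ generated by the $t-x(t)$ with $t\in\cH\cup Z_0$. Put $R'=R/(\mathfrak a+\fm^i)$. It is enough to show that $R'^{\,\Gamma}=L$ for all $i\geq1$.

Let $\rho'$ be the deformation of $\rho$ over $R'$. As $Z_0$ acts through $x$, the character $\det\rho'/\det\rho$ has finite order, so it is trivial. At a split place, $(\tr\rho')^n/\det\rho'$ evaluated at Frobenius comes from $\cH$. So $(\tr\rho')^n=(\tr\rho)^n$. Hence $\tr\rho'=\tr\rho$ wherever $\tr\rho\neq0$, and therefore on $G_{E'}$.

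For $\tau\in\operatorname{Gal}(E'/E)$ let $\cE_\tau$ be the $L$-span of the $\rho'(g)$ with $g$ above $\tau$. Then $\tr\cE_1=L$. The algebra $\cE_1$ maps with nilpotent kernel onto $\ad_1$, the commutant of the commuting matrices $s_\chi$. So it contains an idempotent $\epsilon$ of rank one. The image in $\ad_1$ of the ideal $\sum_\tau\cE_{\tau^{-1}}\epsilon\cE_\tau$ is non-zero and stable under conjugation by $\rho(G_E)$, so it is everything. Thus $1=\sum v_j\epsilon u_j$, with $u_j$ and $v_j$ of opposite degrees, and
\[
\tr\rho'(g)=\sum_j\tr(\epsilon u_j\rho'(g)v_j).
\]
Now $\tr(\epsilon u)\tr(\epsilon v)=\tr(\epsilon u\epsilon v)$ for all matrices $u,v$. So a product $\prod\tr\rho'(g_j)$ with $\prod g_j\in G_{E'}$ lies in $\tr\cE_1=L$. These products span $R'^{\,\Gamma}$.

Let $n=2$. As the Hodge--Tate weights are distinct, there are two cases. Either $\rho$ has Zariski-dense image in $\PGL_2$, or it is induced from a unique quadratic extension, which is then $E'$, and the ratio of its two characters on $G_{E'}$ has infinite order. In both cases the assumption holds.

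Let $y$ be a closed point of $\operatorname{Spec}\T_L$ that agrees with $x$ on $\cH$ and $Z_0$. By the operators at split places, $\rho_y$ and $\rho$ have the same adjoint representation. As $\PGL_2=\mathrm{SO}_3$, we get $\rho_y\cong\rho\otimes\psi$, with $\psi$ of bounded order and unramified outside $S$. The character $\psi\psi^c$ is a self-twist of $\rho$. Suppose that it is non-trivial. For $g\in G_E\setminus G_{E'}$ we then have $\psi(cgcg)=-1$, while the operators at inert places give $\tr\rho_y(cgcg)=\tr\rho(cgcg)$. So $\tr((u^*)^{-1}u)=0$ for $u=\rho(g)$, and by density for all invertible $u$ in the space $\ad_\eta$, $\eta\neq1$, of antidiagonal matrices. But the fixed space of $*$ in $\ad_\eta$ is non-zero and non-degenerate for the trace form, so it contains an invertible matrix. This is a contradiction, so $\psi^c=\psi^{-1}$.

Hence there are finitely many such $y$, and at a smaller level they are all $\Delta$-conjugate to $x$. As $\T_L$ is Noetherian and Jacobson, every $\cH$-eigenform for $x$ is then a generalized $\cH^+$-eigenform for $x$.
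\end{proof}

\begin{rem}
Let $G$ be the norm one group of a totally definite quaternion algebra over $F$ that is split above $p$. Consider a packet with complex multiplication by a field $F'\not\subset F(\zeta_{p^\infty})$. We can write $G=\mathrm{SU}(V)$ with $E$ split above $p$ and $F'\not\subset E(\zeta_{p^\infty})$. Then $a=1$, and the full Hecke eigenspace is an extension
\[
0\to\Pi_1\to\cA[x]\to\Pi_{-1}^{\oplus[F:\Q]}\to0.
\]
This covers the packets of \cite{Lud1}. In the finite slope theory of \cite{JL} the exponent is instead a count of critical embeddings.
\end{rem}

By Proposition \ref{clpt}, only groups $\Gamma$ of exponent two occur at the classical points we have considered. Completed cohomology sees more.

\begin{prop}\label{octa}
Let $F=\Q$, $E=\Q(\sqrt{-283})$ and $n=3$, and let $p\geq5$ split in $E$. There is an unobstructed eigensystem $x$ with $\Gamma\cong\Z/3$ and
\[
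\gr\cA[x]\cong\Pi_1\oplus\Pi_\eta^{\oplus5}\oplus\Pi_{\eta^2}^{\oplus5}.
\]
\end{prop}
\begin{proof}
There is a newform $f$ of weight one, level $283$ and quadratic character, whose projective Galois image is $S_4$ with quadratic subfield $E$ \cite[\S9]{Ser}. Let $W_3$ be its three-dimensional adjoint representation. A $p$-stabilization of $f$ lies in a Hida family \cite[Theorem 3]{Wil}. So it is a limit of ordinary eigenforms $f_j$ of tame level $283$, the same character and weights at least $3$, with coefficients in a fixed field $L$.

The base change to $E$ of the adjoint lift of $f_j$ is regular algebraic and conjugate self-dual. It is cuspidal, because $W_3|_{A_4}$ is irreducible modulo $p$. It is unramified outside $p$, because inertia at $283$ acts through $\operatorname{Gal}(E/\Q)$. By \cite[\S\S13.3, 14.6]{Rog} it descends to $\til G$, with an Iwahori-fixed vector at $283$ and unramified outside $283p$. With their ordinary refinements, these descents give points of the eigenvariety of a fixed space $\til\cA^{\til K}$. This eigenvariety is finite over the space of characters of the diagonal torus of $\GL_3(\Q_p)$, and its points are eigensystems \cite[\S2.3]{Eme}. The characters of our points converge, so a subsequence of the points does. The limit is an eigensystem $x$ with $\rho=W_3|_{G_E}\otimes\chi_{\mathrm{cyc}}^{-1}$.

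The group $\Gamma$ consists of the three characters of $A_4$. If $W_2$ is the irreducible two-dimensional representation of $S_4$, then
\[
\ad=(\operatorname{Sym}^2W_3\otimes\operatorname{sgn})\oplus\textstyle\bigwedge^2W_3,\qquad\ad_1=\operatorname{sgn}\oplus W_2,\qquad\ad_\eta\cong\ad_{\eta^2}\cong W_3.
\]
As $c$ is a transposition, each irreducible constituent $U$ has $\dim U^{c=1}\leq1$. By class field theory, $H^1(G_{\Q,S},U)$ is the space of equivariant homomorphisms to $U$ from the local units above $p$ of the $S_4$-field that kill the global units. Up to isogeny, $U$ occurs $\dim U$ times in the local units and $\dim U^{c=1}$ times in the global units. It is defined over $\Q$, so if it occurs in the global units it also occurs in their closure. Hence $\dim H^1(G_{\Q,S},U)=\dim U^{c=-1}$, and $H^2(G_{\Q,S},U)=0$. So $x$ is unobstructed, with $h_\eta=h_{\eta^2}=2$.

The monomials counted by $m_\eta$ are the two variables of weight $\eta$ and the three quadratic monomials in the variables of weight $\eta^2$. The count for $\eta^2$ is the same.
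\end{proof}

\end{document}
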